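\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\st}{\mathrm{st}}
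\newcommand{\Tot}{\mathrm{Tot}}

\begin{document}

\title{\textbf{Pleasant extensions for arbitrary families of directions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every probability-preserving $\bbZ^d$-system has an extension in which the box factor of any subgroups $H_1,\ldots,H_k$ equals the join, over all nonempty $J\subseteq\{1,\ldots,k\}$, of the $(|J|-1)$-step pro-nilfactors of the subactions of $\sum_{i\in J}H_i$. This extends Austin's theorem on three directions in general position in $\bbZ^2$ to any number of directions, in any position and any dimension. It also proves his conjecture on characteristic factors for polynomial nonconventional averages.

We deduce these results from an inverse theorem for all directional Gowers norms on $(\bbZ/N\bbZ)^d$ with $N$ prime, whose proof is cohomological.
\end{abstract}

\tableofcontents

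\parskip 7pt

\section{Introduction}

This paper takes up the programme of~\cite{AusI,AusII}. It concerns probability-preserving actions $T:\bbZ^d\curvearrowright(X,\mu)$ on standard Borel spaces and the averages
\begin{equation}\label{eq:av}
\frac1N\sum_{n=1}^N\prod_{i=1}^k f_i\circ T^{\bp_i(n)},\qquad f_1,\ldots,f_k\in L^\infty(\mu),
\end{equation}
where the $\bp_i:\bbZ\to\bbZ^d$ are polynomials. Factors $\xi_1,\ldots,\xi_k$ are \textbf{characteristic} if the asymptotic behaviour of~(\ref{eq:av}) in $L^2(\mu)$ is unchanged when each $f_i$ is replaced by $\sfE(f_i\,|\,\xi_i)$. One looks for a `pleasant' extension of the given system, acted on by the same group, in which these factors can be described explicitly.

For linear averages with $d=1$, pro-nilsystems suffice by the work of Host and Kra~\cite{HK} and Ziegler~\cite{Zie}. For linearly independent directions, joins of isotropy factors suffice after an extension~\cite{Aus09,Host,AusI}. The main theorem of Austin's paper~\cite{AusII} treats the first mixed case: for three directions in $\bbZ^2$ in general position with the origin, it is enough to adjoin a two-step pro-nilsystem to the isotropy factors. In the closing remarks of that paper Austin conjectured that, in a sufficiently sated system, every average~(\ref{eq:av}) has characteristic factors that are joins of systems on each of which some nontrivial subgroup acts as a pro-nilsystem.

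We will prove an exact form of this conjecture. Given subgroups $H_1,\ldots,H_k\leq\bbZ^d$, the \textbf{box seminorm} is defined by
\[\|f\|_{H_1,\ldots,H_k}^{2^k}=\bbE_{h\in H_1\times\cdots\times H_k}\int\prod_{\omega\in\{0,1\}^k}\mathrm{C}^{|\omega|}f\circ T^{\omega\cdot h}\,\mathrm{d}\mu,\]
where $\mathrm{C}$ is complex conjugation and $\bbE$ is a limit of F\o lner averages. The \textbf{box factor} $\Z_{H_1,\ldots,H_k}$ is the factor orthogonal to precisely the functions of seminorm zero~\cite{Host,TZ}. We write $\Z_s^H$ for the box factor of $s+1$ copies of $H$. Thus $\Z_0^H$ is the isotropy factor of $H$, and $\Z_s^H$ is the largest factor whose $H$-ergodic components are $s$-step pro-nilsystems~\cite{HK,Gri}. Let $[k]:=\{1,\ldots,k\}$ and $H_J:=\sum_{i\in J}H_i$.

\begin{thm}[Pleasant extensions for all box factors]\label{thm:main}
Every $\bbZ^d$-system has an extension in which
\begin{equation}\label{eq:main}
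\Z_{H_1,\ldots,H_k}=\bigvee_{\emptyset\neq J\subseteq[k]}\Z_{|J|-1}^{H_J}
\end{equation}
for all $k\geq1$ and all subgroups $H_1,\ldots,H_k\leq\bbZ^d$.
\end{thm}

There is no assumption of ergodicity, and the subgroups may be repeated or satisfy any linear relations.

\begin{thm}[Characteristic factors]\label{thm:char}
Every $\bbZ^d$-system has an extension with the following properties. Put $\bp_0:=0$ throughout.

\quad\textbf{(1)}\quad For any distinct nonzero $\bp_1,\ldots,\bp_k\in\bbZ^d$, the averages~(\ref{eq:av}) with $\bp_i(n)=n\bp_i$ have the characteristic factors
\[\xi_i=\bigvee_{\emptyset\neq J\subseteq\{0,\ldots,k\}\setminus\{i\}}\Z_{|J|-1}^{\langle\bp_i-\bp_j:\ j\in J\rangle}.\]
If every subset of $\{\bp_0,\ldots,\bp_k\}$ of size at most $d+1$ is affinely independent, then one may take
\[\xi_i=\Z_{k-1}^{\bbZ^d}\vee\bigvee_{j\neq i}\Z_0^{\langle\bp_i-\bp_j\rangle}.\]

\quad\textbf{(2)}\quad Let $\bp_1,\ldots,\bp_k$ be polynomials such that $\bp_i-\bp_j$ is nonconstant for $0\leq i<j\leq k$, and let $H_{ij}$ be the group of integer points on the line through its leading coefficient. Then the averages~(\ref{eq:av}) have the characteristic factors $\xi_i=\bigvee_{j\neq i}\Z_s^{H_{ij}}$, where $s$ depends only on $d$, $k$ and the degrees.
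\end{thm}

The case $d=2$, $k=3$ of the second assertion in (1) gives the factors of Theorem 1.1 in~\cite{AusII}. Part (2) is Austin's conjecture. Both theorems will follow from a finitary result. In its statement we identify a subspace of $\bbQ^d$ with the reduction modulo $N$ of its integer points.

\begin{thm}[Inverse theorem for directional Gowers norms]\label{thm:fin}
Given subspaces $H_1,\ldots,H_k\leq\bbQ^d$ and $\eta>0$, there is an $M$ with the following property. If $N\geq M$ is prime and $f:(\bbZ/N\bbZ)^d\to\mathbb{C}$ satisfies $|f|\leq1$ and $\|f\|_{H_1,\ldots,H_k}\geq\eta$, then
\[\Big|\bbE_xf(x)\prod_{\emptyset\neq J\subseteq[k]}\psi_J(x)\Big|\geq1/M,\]
where $|\psi_J|\leq1$ and the restriction of $\psi_J$ to each coset of $H_J$ is a nilsequence of degree at most $|J|-1$ and complexity at most $M$. Alternatively, each $\psi_J$ may be taken to be a dual function for $|J|$ copies of $H_J$.
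\end{thm}

Several special lists of subgroups have been treated before. Host's magic extensions~\cite{Host} deal with the coordinate directions. Leng~\cite{Leng} proved Theorem~\ref{thm:fin}, with quasi-polynomial bounds, for coordinate directions together with copies of the whole group, and deduced an ergodic counterpart. Mili\'cevi\'c~\cite{Mil} had treated the analogous norms over $\bbF_p^n$. Frantzikinakis and Kuca~\cite{FK} construct extensions for the list $(\mathbf{e}_1,\mathbf{e}_2,\mathbf{e}_2)$. The lack of a general description of box factors is pointed out by Tao and Ziegler~\cite{TZ}, and Leng notes that it was missing even for the directions considered in~\cite{AusII}.

Our proof takes place in an ultraproduct. Mackey theory reduces the problem to circle-valued functions $f$ whose $k$-fold difference is already structured. We regard this as a partial difference equation modulo structured functions, and show that it has only the zero solution. The obstructions lie in the cohomology of the groups of linear relations among the $H_i$, and Section~\ref{sec:nil} shows that nilsequences account for all of them. (The link between such equations and group cohomology is due to Austin~\cite{AusII,AusPDE}.) This gives~(\ref{eq:main}) without any bound on the steps. The correct steps then come from the primary decomposition
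\begin{equation}\label{eq:CH}
I_1\cdots I_k=\bigcap_{\emptyset\neq J\subseteq[k]}\Big(\sum_{i\in J}I_i\Big)^{|J|},
\end{equation}
proved by Conca and Herzog~\cite[Lemma 3.2]{CH} for nonzero ideals of a polynomial ring that are generated by linear forms.

\section{Some preliminary results on box factors}\label{sec:prelim}

Until the end of Section~\ref{sec:box}, $N$ is an unbounded prime in an ultrapower ${}^*\bbZ$, and $\bbF:={}^*\bbZ/N\,{}^*\bbZ$. A \textbf{space} is a finite-dimensional $\bbQ$-vector space tensored with $\bbF$. All subspaces and linear maps are defined over $\bbQ$.

Each space carries its Loeb probability measure. We use Fubini's theorem for these measures freely, and also the fact that a measurable function is almost surely the standard part of an internal one (see~\cite{ES}). A \textbf{factor} of a space is a translation-invariant $\sigma$-subalgebra. We write $\M(E)$ for the group of measurable maps from $E$ to $\bbT=\bbR/\bbZ$ modulo null sets, and $\M(\B)$ for the subgroup of $\B$-measurable maps. For such a map $u$, let $\|u\|$ be the integral of its distance from $0$, and let $\mathrm{e}(u):=\exp(2\pi\mathrm{i}u)$.

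For a list $\cH=(H_1,\ldots,H_k)$ of subspaces, put
\[\Delta f(x,h):=\prod_\omega\mathrm{C}^{|\omega|}f(x+\omega\cdot h),\]
so that $\|f\|_\cH^{2^k}=\int\Delta f$. A \textbf{dual function} has the form $\bbE_h\prod_{\omega\neq0}g_\omega(x+\omega\cdot h)$ with all $|g_\omega|\leq1$, and these functions generate $\Z_\cH$. The Loeb average over a subspace is the projection onto its invariant functions. Hence these notions agree with those obtained by regarding the space as a discrete group that acts on itself.

Let $\Z_\infty^H:=\bigvee_s\Z_s^H$. For a finite set $\K$ of subspaces, let $\Z_\infty(\K)$ be the join of the box factors of all lists with entries in $\K$. We will use five facts.

\textbf{(P1) Basic properties.} For any action of an Abelian group, $\|f\|_\cH=0$ if and only if $f\perp\Z_\cH$. A product of dual functions is an average of dual functions. The factor $\Z_\cH$ increases when the list is lengthened or its entries are made smaller. If $f$ is measurable with respect to some factor, then so is $\sfE(f\,|\,\Z_\cH)$. See~\cite{Host,TZ}. In particular, the inclusion $\supseteq$ in~(\ref{eq:main}) always holds.

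\textbf{(P2) Lifting and freezing.} Suppose that $f$ is $\Z_{H_1,\ldots,H_k}$-measurable on $E$. If $\ell:E'\to E$ is a linear surjection, then $f\circ\ell$ is $\Z_{\ell^{-1}H_1,\ldots,\ell^{-1}H_k}$-measurable. If $E'\leq E$, then the restriction of $f$ to almost every coset of $E'$ is $\Z_{H_1\cap E',\ldots,H_k\cap E'}$-measurable. Both are clear for dual functions, after shrinking $H_i$ to $H_i\cap E'$ in the second case. We refer to such a restriction as \textbf{freezing} the other variables.

\textbf{(P3) Gluing.} Suppose that on almost every slice $\{y\}\times E$ of $G_0\times E$ there are internal data, including some polynomials in dual functions, that satisfy given internal inequalities. The set of $y$ for which those polynomials can be chosen with complexity at most $M$ is internal, and its measure tends to $1$ as $M\to\infty$. On this set we may choose the data internally in $y$, and the dual functions on the slices then assemble into dual functions on $G_0\times E$. In particular, measurability with respect to a join of box factors of subspaces of $E$ may be checked on almost every slice.

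\textbf{(P4) Concatenation.} Tao and Ziegler~\cite[Theorem 1.13]{TZ} prove, by working in this nonstandard setting, that $\Z_{(H_i)_i}\cap\Z_{(K_j)_j}\subseteq\Z_{(H_i+K_j)_{i,j}}$. By (P1) it follows that if $f$ is $\Z_\infty^K$-measurable, then $\sfE(f\,|\,\Z_\infty(\K))$ is measurable with respect to $\Z_\infty(\{K+K':K'\in\K\})$.

\textbf{(P5) The inverse theorem for the Gowers norms.} Identify $E=\bbF^m$ with $[0,N)^m$. Then $\Z_s^E$ is generated by the standard parts of nilsequences $\Psi(g(x)\G)$. Here $L/\G$ is a standard filtered nilmanifold of degree at most $s$ with $L$ connected and simply connected, $\Psi$ is continuous, and $g$ is an internal polynomial sequence. This is due to Green, Tao and Ziegler~\cite{GTZ}; for $m>1$ see also~\cite{Sze,CGS}.

\section{Cochains whose coboundaries are nilsequences}\label{sec:nil}

Let $A=\bbF^r$. Its nerve $A^\bullet$ has as $n$-simplices the tuples $(x_0,\ldots,x_n)$ modulo a common translation, which form a copy of $A^n$. Let $\delta$ be the usual coboundary operator. We call a member of $\M(A^n)$ \textbf{nil} if it is $\Z_\infty^{A^n}$-measurable. This section shows that a cochain with nil coboundary is the sum of a nil cochain and a coboundary, also in the presence of parameters.

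\begin{prop}\label{prop:NP}
For any spaces $G_0$ and $A$, the complex
\[\M(G_0\times A^q)\big/\M(\Z_\infty^{A^q}),\qquad q\geq0,\]
is exact in every degree.
\end{prop}

A \textbf{simplicial nilmanifold} is a quotient $B_\bullet=L_\bullet/\G_\bullet$, where $L_\bullet$ is a simplicial nilpotent Lie group with $L_0$ trivial and $\G_\bullet$ is a discrete cocompact simplicial subgroup. The nerve of a finite Abelian group is an example. Borel and internal cochains are defined everywhere, and equations between them are required to hold everywhere. Two general lemmas about such cochains are proved in Appendix~\ref{app}.

\subsection{Simplicial models}

\begin{lem}\label{lem:model}
Let $c\in\M(A^p)$ be nil and let $\eps>0$. There are a simplicial nilmanifold $B_\bullet$ and an internal simplicial map $a:A^\bullet\to{}^*B_\bullet$ such that
\begin{itemize}
\item each $L_n$ is connected and simply connected, and $\log\G_n$ is an additive group;
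\item each $a_n$ lifts to a polynomial map $g_n:{}^*\bbZ^{rn}\to{}^*L_n$ of standard degree;
\item each $\pi_n:=\st\circ a_n$ sends Loeb measure to Haar measure;
\item $\|c-\Psi\circ\pi_p\|<\eps$ for some Borel $\Psi:B_p\to\bbT$.
\end{itemize}
\end{lem}

\textbf{Proof}\quad\textbf{Step 1}\quad Let $m=rp$. By (P5), $c$ is within $\eps$ of a Borel function of $\st(g(x)\G)$ for some polynomial sequence $g$ in a nilmanifold $L/\G$. We first make this orbit periodic, following Manners~\cite{Man}. Let
\[L':=\mathrm{poly}(\bbR^m,L)\rtimes\bbR^m,\qquad\G':=\mathrm{poly}(\bbZ^m,\G)\rtimes\bbZ^m.\]
The map $(\phi,t)\G'\mapsto\phi(\{t\})\G$ is well defined, and is continuous where no coordinate of $t$ is an integer. For $\phi(t):=g(Nt)$ and $x\in[0,N)^m$ it sends $(\phi,0)(1,x/N)\G'$ to $g(x)\G$. Write $(\phi,0)=l\gamma$ with $l$ bounded and $\gamma\in{}^*\G'$, and absorb $\st(l)$ into the Borel function. This replaces $g$ by $x\mapsto\gamma(1,x/N)\gamma^{-1}$.

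We may therefore assume that $g$ is a homomorphism with $g(N\,{}^*\bbZ^m)\subseteq{}^*\G$. We may also replace $\G$ by a finite-index subgroup whose logarithm is additive~\cite[Section 5.4]{CG}. Indeed, that subgroup contains all $M^{\mathrm{th}}$ powers in $\G$ for some standard $M$, and we can replace $g(x)$ by $g(ux)$, where $u\equiv1\bmod N$ and $u\equiv0\bmod M$.

\quad\textbf{Step 2}\quad Consider any $N$-periodic polynomial orbit $g(x)\G$ with $g(0)=1$. Among all polynomial lifts $g'$ of this orbit with $g'(0)=1$, choose one with values in a connected rational subgroup $L''$ of least dimension. We claim that the orbit equidistributes in $L''\G/\G$ (compare~\cite{CS}).

If not, apply the quantitative Leibman theorem~\cite[Theorem 8.6]{GT} on a box of side $N^2$. It gives a standard nontrivial horizontal character $\eta$ of $L''$ such that the nonconstant Taylor coefficients of $\eta\circ g'$ are within $O(N^{-2})$ of integers. Write $\eta=n\eta_0$ with $\eta_0$ primitive. Modulo $1$, the polynomial $\eta_0\circ g'$ is $N$-periodic, has standard degree and vanishes at $0$. Its Taylor coefficients are therefore multiples of $1/N$, and since $n$ is prime to $N$ they must be integers. Choose $\gamma_0\in\G\cap L''$ with $\eta_0(\gamma_0)=1$. Then $g'\gamma_0^{-\eta_0\circ g'}$ is a lift with values in $\ker\eta_0$, contradicting minimality.

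\quad\textbf{Step 3}\quad Let $a_n(x):=(g(\alpha x)\G)_\alpha$, where $\alpha$ runs over the finitely many simplicial operators $A^n\to A^p$. By Step 2 this orbit lies in, and equidistributes in, a connected subnilmanifold $B_n=L_n/\G_n$ of a power of $L/\G$, and it has a polynomial lift to $L_n$. Simplicial operators act on these powers by coordinate maps and send orbits into orbits. Hence they respect the $B_n$, and by connectedness also the $L_n$. \qed

\subsection{Polynomial representatives}

Suppose that $P_\bullet\to Q_\bullet$ is a simplicial surjection. Let $P_n^{[j]}$ be the $(j+1)$-fold fibre product of $P_n$ over $Q_n$. The $\bbT$-valued functions on these sets form the \v{C}ech double complex $\check C(P\to Q)$. Choose sections $\sigma_n:Q_n\to P_n$, which need not commute with the face maps. Inserting $\sigma_n$ as a first argument defines an operator $s$ that contracts the $n^{\mathrm{th}}$ row onto the functions on $Q_n$. The usual collating formula, $\kappa:=\pm s(\delta s)^j$ on functions on $P_n^{[j]}$, then defines a quasi-isomorphism
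\[\kappa:\Tot\,\check C(P\to Q)\to C^\bullet(Q).\]
We need only one feature of this formula: $\kappa\Theta(x)$ is a universal signed sum of values of $\Theta$ at tuples whose entries are faces of the lifts $\sigma(x')$ of faces $x'$ of $x$.

Fix a model as in Lemma~\ref{lem:model}. We use this construction twice. The first instance is $L_\bullet\to B_\bullet$, with Borel cochains and with bounded sections that are continuous off closed null sets. The second is
\[P_n:=\{(z,v)\in{}^*\bbZ^{rn}\times{}^*L_n:\ v\G_n=a_n(z\bmod N)\}\to A^n,\]
with internal cochains and with the section given by $z\in[0,N)^{rn}$ and $v=\sigma_n(a_n(z))$. In both cases a \v{C}ech cochain is \textbf{polynomial} if it is the reduction modulo $1$ of a real polynomial of standard degree in the coordinates $\log v$ and $z$ of its arguments. In the second case the coefficients may be nonstandard.

\begin{lem}\label{lem:cech}
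In both cases, $\kappa$ remains a quasi-isomorphism when restricted to polynomial cochains. In the second case it sends polynomial cochains to nil cochains.
\end{lem}

\textbf{Proof}\quad The $j^{\mathrm{th}}$ column for $L\to B$ consists of the cochains on $\log L_\bullet\times(\log\G_\bullet)^j$. Lemma~\ref{lem:poly} applies to each column, and this settles the first case.

The same argument applies to ${}^*\bbZ^{r\bullet}\to A^\bullet$, whose columns are the cochains on the nerves of the groups ${}^*\bbZ^{r(j+1)}$. For each $n$ there are polynomial maps over $A^n$ in both directions between ${}^*\bbZ^{rn}$ and $P_n$, namely $z\mapsto(z,g_n(z))$ and the projection. So the projection induces a homotopy equivalence on each row, both for polynomial and for internal cochains. This settles the second case.

Now let $b=\kappa\Theta$ with $\Theta$ polynomial on $P$. Then $b(x)$ is a polynomial in the coordinates of finitely many lifts $(z,v)$ of faces of $x$. Let $t$ be a large standard integer. Up to a null set, partition the domain into countably many cells $U$, on each of which every $z/N$ and every $v$ stays in a small ball. By (P5) we can do this with each $1_U$ nil.

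Consider a $t$-dimensional parallelepiped with all its vertices in $U$. Each of the resulting tuples $(z_\omega)$ is a parallelepiped over ${}^*\bbZ$. The corresponding tuple $(v_\omega)$ therefore lies in $\mathrm{HK}^t(L_n)\G_n^{2^t}$, where $\mathrm{HK}^t$ is the Host--Kra cube group of a rational filtration to which $g_n$ is adapted. This group is rational and $(v_\omega)$ is close to the diagonal, so $(v_\omega)$ lies in $\mathrm{HK}^t(L_n)$ itself if the balls are small enough. Hence $\log v_\omega$ is a polynomial in $\omega$ whose degree is bounded independently of $t$. For $t$ large, the alternating sum of $b$ over the parallelepiped vanishes.

Writing $Df:=\bbE_h\prod_{\omega\neq0}\mathrm{C}^{|\omega|+1}f(\,\cdot+\omega\cdot h)$, we obtain $D(\mathrm{e}(b)1_U)=\mathrm{e}(b)D1_U$ on $U$. The subset of $U$ on which $D1_U$ vanishes has Gowers norm zero, so it is null. Thus $\mathrm{e}(b)1_U$ is nil for each $U$. \qed

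\subsection{Completion of the proof of exactness}

\begin{lem}\label{lem:approx}
Let $q\geq1$ and $\eps>0$, and suppose that $b\in\M(A^q)$ has nil coboundary. Then there are a nil $\nu\in\M(A^q)$ and some $b'\in\M(A^{q-1})$ such that
\[\|b-\nu-\delta b'\|=O(\eps)\quad\hbox{and}\quad\|\nu\|+\|b'\|=O(\|b\|),\]
with implied constants that depend only on $q$.
\end{lem}

\textbf{Proof}\quad We may assume that $\eps\leq\|b\|$ and that $\eps$ is small. Apply Lemma~\ref{lem:model} to $\delta b$. Then $\|\delta\Psi\|=O(\eps)$, so by Lemma~\ref{lem:small} we may alter $\Psi$ by $O(\eps)$ to make it a cocycle. By transfer, Lemma~\ref{lem:small} also applies to internal cochains on $A^\bullet$. We choose internal representatives of measurable cochains where they are needed.

Suppose first that $\|b\|$ is below a small constant. By Lemma~\ref{lem:small}, $\Psi=\delta\phi$ with $\|\phi\|=O(\|b\|)$. Put $\nu:=\phi\circ\pi_q$. Then $\|\delta(b-\nu)\|=O(\eps)$, so $b-\nu$ is within $O(\eps)$ of an internal cocycle. That cocycle has size $O(\|b\|)$, and hence equals $\delta b'$ with $\|b'\|=O(\|b\|)$.

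Otherwise the bound on $\nu$ and $b'$ is automatic. Lemma~\ref{lem:cech} gives $\Psi=\delta\phi+\kappa\Theta$ for a polynomial cocycle $\Theta$ on $L$. Let $\Theta_P$ be its lift to $P$. Then $\kappa\Theta_P=(\kappa\Theta)\circ a$. Since $\kappa\Theta$ is continuous almost everywhere, the standard part of $\kappa\Theta_P$ is $(\kappa\Theta)\circ\pi$ almost surely. So the internal cocycle $\delta(b-\phi\circ\pi_q)-\kappa\Theta_P$ has size $O(\eps)$, and equals $\delta e$ with $\|e\|=O(\eps)$. Thus
\[\delta(b-\phi\circ\pi_q-e)=\kappa\Theta_P.\]
As $\kappa$ is a quasi-isomorphism on polynomial cochains, it follows that
\[b-\phi\circ\pi_q-e=\kappa\Theta'+\delta b'\]
for a polynomial $\Theta'$ and an internal $b'$. The cochain $\nu:=\phi\circ\pi_q+\kappa\Theta'$ is nil by Lemma~\ref{lem:cech}. \qed

\textbf{Proof of Proposition~\ref{prop:NP}}\quad The complex vanishes in degree $0$. In degree $q\geq1$, freezing and gluing extend Lemma~\ref{lem:approx} to cochains on $G_0\times A^q$, with `nil' meaning $\Z_\infty^{A^q}$-measurable. The remainder $b-\nu-\delta b'$ again has nil coboundary, so we can iterate with errors that decrease geometrically. The resulting series of cochains $\nu$ and $b'$ converge, and their sums express $b$ as a nil cochain plus a coboundary. \qed

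\section{Box factors for arbitrary directions}\label{sec:box}

\subsection{Overview and first reductions}

Most of this section is devoted to the following weak form of~(\ref{eq:main}). The steps are recovered in Subsection~\ref{subs:steps}.

\begin{thm}\label{thm:coarse}
For any list $\cH=(H_1,\ldots,H_k)$ of subspaces of a space $G$, we have $\Z_\cH\subseteq\bigvee_i\Z_\infty^{H_i}$.
\end{thm}

We use induction on the largest codimension $c$ of any $H_i$, and for fixed $c$ on $k$. The ambient space is allowed to vary. The result is trivial if $c=0$, if $k=1$ or if some $H_i$ is zero. The outer inductive hypothesis says that, in any space,
\begin{equation}\label{eq:IH}
\Z_\infty(\K)=\bigvee_{K\in\K}\Z_\infty^K\quad\hbox{if every $K\in\K$ has codimension less than $c$.}
\end{equation}
If $H_{[k]}\neq G$, we apply this on each coset of $H_{[k]}$ and use (P3). So assume that $H_{[k]}=G$.

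Suppose that $k=2$. Write $G=K\oplus A_1\oplus A_2$ with $H_i=K\oplus A_i$, and let $f_\theta$ be the Fourier coefficients along $K$ of an internal function $f$ bounded by $1$. Then
\[\|f\|_{H_1,H_2}^4=\sum_\theta\|f_\theta\|_{A_1,A_2}^4\quad\hbox{and}\quad\sum_\theta\|f_\theta\|^2_{A_1,A_2}\leq1.\]
If $f$ has positive seminorm then so does some $f_\theta$. In that case $f$ correlates with the product of a character, an $H_1$-invariant function and an $H_2$-invariant function, as required.

From now on let $k\geq3$ and $\W:=\bigvee_i\Z_\infty^{H_i}$. Let $\Z_J$ denote the box factor of the sublist $(H_i)_{i\in J}$. By the inner induction, $\Z_J\subseteq\W$ for all $J\subsetneq[k]$.

\subsection{Reduction to a difference equation}

The commutator argument in the next proof is of the kind used by Furstenberg and Weiss~\cite{FW} and by Host and Kra~\cite{HK}. We use the Furstenberg--Zimmer and Mackey--Zimmer theories for the discrete group $G$. They hold without countability assumptions by~\cite{Jam,JT}.

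\begin{prop}\label{prop:eq}
The factor $\W\vee\Z_\cH$ is generated by $\W$ and those $f\in\M(G)$ for which $\Delta\mathrm{e}(f)$ is measurable with respect to the $\sigma$-algebra $\W^{[k]}$ generated by the copies of $\W$ at the $2^k$ vertices.
\end{prop}

\textbf{Proof}\quad\textbf{Step 1}\quad We first show that $\W\vee\Z_\cH$ is a compact extension of $\W$. Fix $i$, and let $\xi$ be bounded and orthogonal to the maximal $H_i$-compact extension of $\W$. For bounded $g$ and $\eps>0$, the set of $h\in H_i$ with $\|\sfE(\xi\cdot g(\,\cdot+h)\,|\,\W)\|_2>\eps$ has upper Banach density zero. It therefore contains no set of positive Loeb measure. Every dual function for $\cH$ has the form $\bbE_{h\in H_i}w_h\cdot g(\,\cdot+h)$, where each $w_h$ is a dual function for the sublist without $H_i$ and so is $\W$-measurable. Hence $\xi\perp\Z_\cH$. The extension is thus compact for each $H_i$, and so for their sum $G$.

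It follows that the extension is generated by factors of the form $\bfX=\W\ltimes_\rho L/L'$. Here $L$ is a compact Lie group acting faithfully on $L/L'$, and the group extension $\hat\bfX=\W\ltimes_\rho L$ is ergodic. Fix one such factor. The right translations by $L$ are automorphisms of $\hat\bfX$, so they preserve its box factors. Therefore
\[\W\vee\Z_J(\hat\bfX)=\W\ltimes_\rho L/L_J\]
for some closed normal subgroups $L_J$.

If $g\in L^\infty(\bfX)$ and $w\in L^\infty(\W)$, then any box seminorm of $gw$ has the same value in $G$ as in $\hat\bfX$. So $g$ is orthogonal to $\W\vee\Z_J$ in one of these systems if and only if it is so in the other. For $J=[k]$ this gives $L_{[k]}\leq L'$, and hence $L_{[k]}=1$. For $J\neq[k]$ it gives $L_JL'=L$, so $L_J$ is transitive on $L/L'$.

\quad\textbf{Step 2}\quad Consider the cube integral $\bbE_h\int\prod_\omega g_\omega\circ T^{\omega\cdot h}$ on $\hat\bfX$. An element of $L_J$ acts trivially on $\Z_J(\hat\bfX)$. Averaging first over the directions in $J$, we see that the integral is unchanged when this element is applied to all the $g_\omega$ with $\omega|_J=0$. If $J\cup J'=[k]$, the commutator of two such operations affects $g_0$ alone. It must therefore fix every dual function. Thus
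\[[L_J,L_{J'}]\leq L_{[k]}=1\quad\hbox{whenever }J\cup J'=[k].\]

The $k\geq3$ groups $L_{[k]\setminus\{i\}}$ are transitive and commute with one another. Two commuting transitive groups are each other's centralizers. So all of these groups equal a single Abelian group $U$, which is its own centralizer. Since $L_{\{i\}}$ commutes with $L_{[k]\setminus\{i\}}$, we also have $L_{\{i\}}\leq U$.

\quad\textbf{Step 3}\quad We claim that $L=U$. The coordinate $l\in L/L_{\{i\}}$ is measurable with respect to $\W$ and a single bounded $H_i$-invariant function $\varphi(x,l)$. So $\varphi(x,\cdot)\in L^2(L/L_{\{i\}})$ almost surely has trivial stabilizer under left translation, and $\varphi(x+h,\rho_h(x)l)=\varphi(x,l)$ for $h\in H_i$. A Borel cross-section for this translation action now gives a $\W$-measurable map $\tau_i:G\to L/U$ such that
\[\rho_h(x)=\tau_i(x+h)\tau_i(x)^{-1}\bmod U\qquad\hbox{for }h\in H_i.\]

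Choose linear maps $\ell_i:G\to H_i$ that sum to the identity and satisfy $\ell_i|_{H_k}=0$ for $i<k$. Multiply the expressions above along the path from $x$ to $x+g$ with steps $\ell_1g,\ldots,\ell_kg$. This gives a measurable function $\lambda$ on $G^2$ such that, for each $g$, $\lambda(x,x+g)=\rho_g(x)\bmod U$ almost surely. By Fubini, $\lambda(x_*,x')=\lambda(x,x')\lambda(x_*,x)$ almost surely on $G^3$.

Fix a typical $x_*$ and put $\tau:=\lambda(x_*,\cdot)$. Then $\tau(x+g)=\rho_g(x)\tau(x)$ almost surely for almost every $g$. The set of such $g$ is a subgroup, so it is all of $G$. Moreover, $\tau$ is the product of $\tau_k$ and an $H_k$-invariant function, so it is $\W$-measurable. Hence $\rho$ is a coboundary modulo $U$, and ergodicity forces $L=U$.

\quad\textbf{Step 4}\quad Now $\bfX$ is generated over $\W$ by functions $\mathrm{e}(f)$ such that $f(\,\cdot+g)-f\in\M(\W)$ for all $g\in G$. Each of these correlates with $\W\vee\Z_\cH$, so $\|w\,\mathrm{e}(f)\|_\cH>0$ for some $w\in L^\infty(\W)$. Therefore $\sfE(\Delta\mathrm{e}(f)\,|\,\W^{[k]})\neq0$. The quotient of this function by $\Delta\mathrm{e}(f)$ is invariant under all translations of $G\times\prod_iH_i$. It is therefore a nonzero constant. \qed

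\subsection{A relative independence lemma}

It remains to show that the functions $f$ in Proposition~\ref{prop:eq} are $\W$-measurable. The hypothesis~(\ref{eq:IH}) enters through the following lemma. Its last step, in which the far vertex of a cube is frozen, is the idea behind Host's magic extensions.

\begin{lem}\label{lem:indep}
Let $E_0,\ldots,E_q$ be linearly independent subspaces of a space $Y$. Let $\K$ be a finite set of subspaces of codimension at most $c$, closed under sums and under adding any $E_j$. Put
\[\I:=\bigvee_j\Z_0^{E_j}\quad\hbox{and}\quad\D_K:=\bigvee_{j:\,E_j\leq K}\big(\Z_\infty^K\cap\Z_0^{E_j}\big).\]
If $u$ is bounded and $\bigvee_{K\in\K}\Z_\infty^K$-measurable, then $\sfE(u\,|\,\I)$ is $\bigvee_{K\in\K}\D_K$-measurable.
\end{lem}

\textbf{Proof}\quad We use induction on $|\K|$, the empty case being trivial. Let $K$ be a minimal member of $\K$. The set $\K':=\K\setminus\{K\}$ still satisfies the hypotheses. Let $\K^+$ consist of the members that strictly contain $K$. It suffices to consider $u=gg'$, where $g$ is $\Z_\infty^K$-measurable and $g'$ is $\bigvee_{K'\in\K'}\Z_\infty^{K'}$-measurable.

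Let $\C:=\D_K\vee\Z_\infty(\K^+)\subseteq\Z_\infty^K$. If $g$ is $\C$-measurable, the conclusion follows from~(\ref{eq:IH}), the inclusion $\D_K\subseteq\I$ and the result for $\K'$. So it is enough to show that $g\perp\C$ implies $gg'\perp\I$.

Suppose that $\int gg'\prod_jb_j\neq0$, with each $b_j$ bounded and $E_j$-invariant. Put
\[S:=\{j:E_j\leq K\},\qquad z:=g'\prod_{j\notin S}b_j,\qquad\K'':=\K'\cup\{E_j:j\notin S\}.\]
Then $z$ is $\Z_\infty(\K'')$-measurable, and $K+K''\in\K^+$ for every $K''\in\K''$. By Cauchy--Schwarz, $\int\Delta g\,\Delta z\neq0$, where $\Delta$ refers to the list $(E_j)_{j\in S}$ and the integral is over $Y\times E_S$ with $E_S:=\bigoplus_{j\in S}E_j$. By (P2), $\Delta g$ is $\Z_\infty^{K\times E_S}$-measurable and $\Delta z$ is $\Z_\infty(\{K''\times0:K''\in\K''\})$-measurable. So by (P4), $\Delta g$ correlates with a function $z'$ that is measurable with respect to $\Z_\infty(\{K^+\times E_S:K^+\in\K^+\})$.

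Choose a complement to $E_S$ in $Y$, and freeze the $E_S$-coordinate of the vertex $\omega=(1,\ldots,1)$. Then $z'$ becomes a $\Z_\infty(\K^+)$-measurable function on $Y$, and each factor of $\Delta g$ with $\omega\neq0$ becomes $\D_K$-measurable. For a set of frozen values of positive measure the correlation persists. Thus $g$ is not orthogonal to $\C$. \qed

\subsection{Solving the difference equation}

For $\bp=(p_1,\ldots,p_k)\in\bbZ_{\geq0}^k$, let $G^\bp$ be the space of arrays
\[x_\ba=x+h_{1,a_1}+\cdots+h_{k,a_k},\qquad0\leq a_i\leq p_i,\]
with $x\in G$ and $h_{i,a}\in H_i$. Omitting a slice in direction $i$ is a face map, and these maps define commuting coboundary operators $\delta_1,\ldots,\delta_k$ on the groups $\M(G^\bp)$. For $J\subseteq[k]$, let $\Tot_J$ denote the total complex formed from the degrees $\bp$ supported in $J$ and the operators $\delta_i$ with $i\in J$.

Call the subspaces $H_J$ with $J\neq\emptyset$ \textbf{flats}. If $F$ is a flat or zero, define a factor of $G^\bp$ by
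\[\B_F^\bp:=\bigvee_\ba\ \bigvee_{\mathrm{flats}\ F'\geq F}\Z_\infty^{x_\ba^{-1}F'},\]
where $x_\ba:G^\bp\to G$ is the vertex map. By (P2), the groups $\M(\B_F^\bp)$ form a subcomplex. Let
\[\Q^\bp:=\M(G^\bp)/\M(\B_0^\bp).\]
We have $\B_0^{\mathbf{0}}=\W$, and the functions in Proposition~\ref{prop:eq} satisfy
\begin{equation}\label{eq:pde}
\delta_1\cdots\delta_kf=0\quad\hbox{in }\Q^{(1,\ldots,1)}.
\end{equation}

\begin{lem}\label{lem:rows}
Fix $i$ and all $p_j$ with $j\neq i$. The resulting $\delta_i$-complex $\M(\B_F^\bp)$ is exact in positive degrees. Its cocycles of degree $0$ lie in $\M(\B_{F+H_i}^\bp)$.
\end{lem}

\textbf{Proof}\quad Write $Y_q$ and $\B_q$ for $G^\bp$ and $\B_F^\bp$ when $p_i=q$. Let $Y_{-1}:=Y_0/H_i$, and let $\B_{-1}$ be the $H_i$-invariant part of $\B_0$. We may identify $Y_q$ with $Y_{-1}\times H_i^{q+1}$. Let $E_0,\ldots,E_q$ be the displayed copies of $H_i$.

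We have
\[x_\ba^{-1}F'+x_{\ba'}^{-1}F''=x_\ba^{-1}\Big(F'+F''+\sum_{j:\,a_j\neq a'_j}H_j\Big).\]
Also, adding $E_j$ to $x_\ba^{-1}F'$ gives $x_\ba^{-1}(F'+H_i)$ if $j=a_i$, and has no effect otherwise. So Lemma~\ref{lem:indep} applies to the subspaces that define $\B_q$. For $q=0$ it gives the second assertion. For $q\geq1$, if $E_j\leq x_\ba^{-1}F'$ then this subspace can be written with $a_i\neq j$. Hence, by (P2), for every $q\geq0$,
\begin{quote}
$(\ast)$\quad the conditional expectation of a $\B_q$-measurable function, given all measurable functions of the $q+1$ facets, is measurable with respect to the copies of $\B_{q-1}$ on those facets.
\end{quote}

We now use the resampling idea of the Aldous--Hoover theorem (see~\cite{ES}). Let $u_q\in\M(\B_q)$ be a cocycle, with $q\geq1$. For $m=q-1,\ldots,-1$ in turn, use $(\ast)$ to choose a $\B_m$-measurable function $u_m:Y_m\to[0,1]$ such that the conditional law of $u_{m+1}$, given all functions of the facets, is a Borel function of the values of $u_m$ on the facets.

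Label the slices of $Y_{q+1}$ by $*,0,\ldots,q$. Each proper subset $\tau$ of the labels gives a random variable $u(\tau)$, namely $u_{|\tau|-1}$ evaluated on that face. A function of $\tau$ that is orthogonal to all products of functions of its facets is also orthogonal to all products of functions of faces not containing $\tau$, as one sees by freezing the other slices. So the $u(\tau)$ can be generated one at a time, in any order compatible with inclusion, each being a Borel function of the values on its facets and of a fresh uniform random variable. This Borel function depends only on $|\tau|$.

We can therefore start from the variables $u(\tau)$ with $*\notin\tau$, which are defined on $Y_q$, and simulate the variables $u(\{*\}\cup\tau)$. For $\tau=\emptyset$ we use an external uniform variable $\xi_{-1}$. For $|\tau|=m+1\geq1$ we use $\xi_m$ evaluated on the face $\tau$, where $\xi_m=P_m/N\bmod1$ for some polynomial $P_m:Y_m\to\bbF$ of degree at most $2^{q+2}$. The values of a random such polynomial at any $2^{q+2}$ distinct points are independent and uniform. So a second-moment computation shows that, for almost every choice of the $P_m$, these new variables are uniform, mutually independent, and jointly independent of the $u(\tau)$ on $Y_q$. Each $\xi_m$ is a polynomial phase, and hence is $\B_m$-measurable.

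The simulated family has the same law as the original one, so it satisfies the cocycle identity on the facets of $\{*,0,\ldots,q\}$. Fix a typical value of $\xi_{-1}$. The simulated $u(\{*,0,\ldots,q-1\})$ is then a member $b$ of $\M(\B_{q-1})$, and that identity reads $u_q=\delta_ib$. \qed

\begin{prop}\label{prop:acyclic}
For every nonempty $J\subseteq[k]$, the complex $\Tot_J\Q$ is exact in every degree.
\end{prop}

\textbf{Proof}\quad For $i\in J$, Lemma~\ref{lem:rows} shows that the inclusion of $\M(\B_{F+H_i})$ into $\M(\B_F)$ is a quasi-isomorphism on each row in direction $i$, and hence on $\Tot_J$. Applying this for each $i\in J$ in turn, we may replace $\Q$ by $\M(G^\bp)/\M(\B^\bp_{H_J})$.

Write $G=G_0\oplus H_J$, and let $A$ be the kernel of the addition map $\prod_{i\in J}H_i\to H_J$. If $\bp$ is supported in $J$, then
\[G^\bp=G_0\times\Big(\prod_{i\in J}H_i^{p_i+1}\Big)\Big/A,\]
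with $A$ embedded diagonally, and $\B_{H_J}^\bp$ is the factor $\Z_\infty$ of the second summand. Consider now the spaces
\[G_0\times\Big(A^{q+1}\times\prod_{i\in J}H_i^{p_i+1}\Big)\Big/A,\qquad q\geq0.\]
On each of them take the measurable $\bbT$-valued functions, modulo those measurable with respect to $\Z_\infty$ of the second summand. These groups form a complex in $\bp$ and $q$.

For fixed $\bp$ these spaces are $G^\bp\times A^{q+1}$. For fixed $q$ they are $(G_0\times A^{q+1}/A)\times\prod_iH_i^{p_i+1}$. In both descriptions the remaining face maps omit coordinates of a product. Such a complex is a resolution of the functions on its base: a primitive of a cocycle is obtained by freezing the first coordinate, and by (P2) this preserves $\Z_\infty$-measurability. Computing the total cohomology in these two ways identifies the cohomology of $\Tot_J\Q$ with that of the complex in Proposition~\ref{prop:NP}, which is zero. \qed

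\textbf{Proof of Theorem~\ref{thm:coarse}}\quad For disjoint $J$ and $J'$, let $C(J,J')$ be the subcomplex of $\Tot_{J\cup J'}\Q$ formed from the degrees with $p_i\geq1$ for all $i\in J'$. For $i\notin J\cup J'$ there is an exact sequence
\[0\to C(J,J'\cup\{i\})\to C(J\cup\{i\},J')\to C(J,J')\to0.\]
By Proposition~\ref{prop:acyclic} and induction on $|J'|$, the complex $C(J,J')$ is exact whenever $J\neq\emptyset$.

Suppose that $\delta_1\cdots\delta_jf=0$ in $\Q$. Then $\delta_1\cdots\delta_{j-1}f$ is a cocycle in the lowest degree of $C(\{j\},[j-1])$, so it vanishes too. Starting from~(\ref{eq:pde}), we conclude that $f=0$ in $\Q^{\mathbf{0}}$, which means that $f$ is $\W$-measurable. Proposition~\ref{prop:eq} now gives $\Z_\cH\subseteq\W$. \qed

\subsection{Finding the correct steps}\label{subs:steps}

\begin{thm}\label{thm:sharp}
The identity~(\ref{eq:main}) holds for any subspaces $H_1,\ldots,H_k$ of a space $G$.
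\end{thm}

We first recall the calculus of nilcharacters. Let $G=G_0\oplus F$ and $s\geq1$. Functions on $G_0\times E$ will be written without their $G_0$-variable. For functions $\theta$, $\theta'$ on $G_0\times E$ whose values are complex unit vectors, write $\theta\sim\theta'$ if $\theta\otimes\overline{\theta'}$ is $\Z_{s-1}^E$-measurable. In that case, any factor that contains $\Z_{s-1}^E$ and measures $\theta'$ also measures $\theta$.

The space $L^2(\Z_s^F)$ is spanned by products of $\Z_{s-1}^F$-measurable functions with coordinates of functions $\chi(x,\ldots,x)$. Here $\chi$ is an internal family, indexed by $G_0$, of symmetric multilinear nilcharacters on $F^s$ of bounded complexity. For linear maps $t_1,\ldots,t_s:E\to F$, these have the following properties.
\begin{itemize}
\item[(N1)] The $\sim$-class of $\chi(t_1,\ldots,t_s)$ is symmetric in the $t_j$, is additive in each $t_j$ (sums becoming tensor products), and is unchanged when constants are added to the $t_j$.
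\item[(N2)] If at most $m$ of the $t_j$ are nonzero on $E'\leq E$, then $\chi(t_1,\ldots,t_s)$ is $\Z_m^{E'}$-measurable.
\end{itemize}
For $s=1$ one takes characters of $F$. For $s\geq2$ these statements are (P3) and (P5) combined with the splitting, decomposition and multilinearization results of~\cite[Appendix E]{GTZ}. Those are stated over ${}^*\bbZ$. They apply over $\bbF$ because, in a basis of $E$ that makes the $t_j$ integral, reduction modulo $N$ only adds constants to the $t_j$ on each of finitely many $\Z_1^E$-measurable sets.

We also need one observation. Suppose that $\theta(\,\cdot+h)\sim\theta$ for all $h\in E$, and that $\C$ is a factor containing $\Z_{s-1}^E$. Then
\begin{equation}\label{eq:01}
\sfE(\theta\,|\,\C)=1_\Omega\,\theta\quad\hbox{for some }\Omega\subseteq G_0.
\end{equation}
Indeed, the matrices $\theta(\,\cdot+h)\theta^*$ are $\C$-measurable. For $h=0$ this gives $\sfE(\theta\,|\,\C)=\lambda\theta$ with $\lambda$ scalar. For general $h$ it shows that $\lambda$ is $E$-invariant. Then $\lambda$ is $\C$-measurable, so $\lambda^2=\lambda$.

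\textbf{Proof of Theorem~\ref{thm:sharp}}\quad We may assume that no $H_i$ is zero. Let $\W_0\subseteq\Z_\cH$ be the right-hand side of~(\ref{eq:main}). By Theorem~\ref{thm:coarse}, $\Z_\cH$ lies in the join of $\W_0$ and the factors $\Z_\infty^F$ of all flats $F$. We remove these factors one at a time, in order of increasing dimension.

Let $F$ be the next flat, and let $\Y$ be the join of $\W_0$ and the factors $\Z_\infty^{F'}$ of all later flats. Put $J:=\{i:H_i\leq F\}$ and $\Y_s:=\Y\vee\Z_s^F$. We know that $\Z_\cH\subseteq\bigvee_s\Y_s$ and that $\Y_{|J|-1}=\Y$. So it suffices to prove that
\begin{equation}\label{eq:drop}
\sfE(u\,|\,\Y_s)=\sfE(u\,|\,\Y_{s-1})\quad\hbox{for all }u\in L^2(\Z_\cH)\hbox{ and }s\geq|J|.
\end{equation}

Let $\A=(A_1,\ldots,A_s)$ consist of the $H_i$ with $i\in J$ and $s-|J|$ copies of $F$. Let $\K$ be the set of flats not contained in $F$. Let $\Z'$ be the join of the box factors of all lists obtained by appending members of $\K$ to $\A$. Then $\Z'$ contains both $\Z_\cH$ and $\Y_{s-1}$. Hence~(\ref{eq:drop}) will follow if $\sfE(\theta\,|\,\Z')$ is $\Y_{s-1}$-measurable for every $\theta=\chi(x,\ldots,x)$ as above. Using~(\ref{eq:01}), and making $\chi$ trivial off $\Omega$, we may assume that $\theta$ is itself $\Z'$-measurable.

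\quad\textbf{Step 1}\quad We show that $\chi(t_1,\ldots,t_s)$ is $\Y_{s-1}$-measurable for all linear maps $t_j:F\to A_j$. Let $E:=\prod_jA_j$, and form $\Delta\theta$ on $G_0\times F\times E$ for the list $\A$, using tensor products. Apply~(\ref{eq:01}) to $\Delta\theta$ and
\[\C:=\Z_{s-1}^{F\times E}\vee\bigvee_{\mathrm{flats}\ F'\gneq F}\Z_\infty^{F'\times E},\]
and put $\psi:=(1-1_\Omega)\theta$ for the resulting set $\Omega$. Then $\Delta\psi$ is $\Z_\infty^{F\times E}$-measurable and orthogonal to $\C$. By (P4) and Theorem~\ref{thm:coarse}, it is orthogonal to $\Z_\infty(\{K\times0:K\in\K\})$. Thus every coordinate of $\psi$ has seminorm zero for each of the lists that define $\Z'$. Since $\psi$ is $\Z'$-measurable, it vanishes. Therefore $\Delta\theta$ is $\C$-measurable.

By (N1), $\Delta\theta(x,h)$ is equivalent to $\chi(s!h_1,h_2,\ldots,h_s)$ or its conjugate. So this last function is $\C$-measurable too. Restrict it to a typical coset of the graph of $(t_1/s!,t_2,\ldots,t_s)$. The claim now follows from (P2) and (N1).

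\quad\textbf{Step 2}\quad We next do some linear algebra over $\bbQ$. Let $V\leq F^{\otimes s}$ be spanned by the pure tensors that contain factors from all the $H_i$, $i\in J$, in distinct positions. For nonempty $J'\subseteq J$, let $V_{J'}$ be spanned by the pure tensors with at least $|J'|$ factors in $H_{J'}$. Apply~(\ref{eq:CH}) to the ideals of $\mathrm{Sym}(F\otimes\bbQ^s)$ generated by the $H_i\otimes\bbQ^s$, and take the part of multidegree $(1,\ldots,1)$. This gives $V=\bigcap_{J'}V_{J'}$, and hence $V^\perp=\sum_{J'}V_{J'}^\perp$.

The identity map of $F^{\otimes s}$ lies in $V\otimes(F^*)^{\otimes s}+F^{\otimes s}\otimes V^\perp$. Each $V_{J'}^\perp$ is spanned by pure tensors with at most $|J'|-1$ factors that are nonzero on $H_{J'}$. So $\mathrm{id}^{\otimes s}$ is a finite sum of tensors $t_1\otimes\cdots\otimes t_s$ of endomorphisms of $F$, each of one of two kinds:
\begin{itemize}
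\item after a permutation, $t_j(F)\leq A_j$ for every $j$;
\item for some $J'$, at most $|J'|-1$ of the $t_j$ are nonzero on $H_{J'}$.
\end{itemize}
By (N1), $\theta$ is equivalent to the tensor product of the corresponding functions $\chi(t_1,\ldots,t_s)$. Those of the first kind are $\Y_{s-1}$-measurable by Step 1. Those of the second kind are $\W_0$-measurable by (N2). Hence $\theta$ is $\Y_{s-1}$-measurable. \qed

\textbf{Proof of Theorem~\ref{thm:fin}}\quad If no $M$ works, take an ultraproduct of counterexamples with $M\to\infty$. The result is a function $f$ of positive seminorm that is orthogonal to all products $\prod_J\psi_J$ of the stated kind with standard complexity. These products span the $L^2$ space of the right-hand side of~(\ref{eq:main}), by (P1) for dual functions and by (P3) and (P5) for nilsequences. This contradicts Theorem~\ref{thm:sharp}. \qed

\section{Construction of the pleasant extensions}

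We now return to $\bbZ^d$-systems. Leng~\cite{Leng}, building on an argument of Tao, showed that finitary inverse theorems yield structured extensions. Satedness allows a short version of this deduction.

When $k\geq2$, replacing an entry $H_i$ by a subgroup of finite index does not change the box factor. Indeed, $\|f\|_\cH^{2^k}$ is then an average over $H_i$ of nonnegative terms. So the replacement multiplies it by at most the index, and by (P1) cannot make a positive value vanish.

\begin{lem}\label{lem:transfer}
If $f\in L^\infty(\mu)$ and $\|f\|_{H_1,\ldots,H_k}>0$, then in some extension $f$ is not orthogonal to $\bigvee_J\Z_{|J|-1}^{H_J}$. If the $H_i$ are linearly independent, the same holds for $\bigvee_i\Z_0^{H_i}$.
\end{lem}

\textbf{Proof}\quad The case $k=1$ is trivial. Otherwise we may assume that each $H_i$ consists of all the integer points in its span. We may also assume that $|f|\leq1$, and that $X$ is compact metric with $T$ continuous.

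For a large prime $N$, let $\Lambda:=[0,\alpha N)^d\subset(\bbZ/N\bbZ)^d$ and $f_x(n):=f(T^nx)1_\Lambda(n)$. Choose the constant $\alpha>0$ so small that every $\cH$-cube modulo $N$ with vertices in $\Lambda$ is an $\cH$-cube over $\bbZ$. Then $\int\|f_x\|_\cH^{2^k}\,\mathrm{d}\mu(x)$ is a weighted average of the integrals that define $\|f\|_\cH^{2^k}$, and the weight is asymptotically a fixed continuous function of $h/N$. So it converges to a positive multiple of $\|f\|_\cH^{2^k}$.

Apply Theorem~\ref{thm:fin} for those $x$ for which $f_x$ has large seminorm. After adjusting phases, and using zero functions for the other $x$, we obtain dual functions $\psi_{J,x}$, measurable in $x$, such that
\[\int\bbE_{n\in\Lambda}f(T^nx)\prod_J\psi_{J,x}(n)\,\mathrm{d}\mu(x)\]
stays bounded away from zero.

Let $\mathbb{D}$ be the closed unit disc and $\tilde X:=X\times\prod_J\mathbb{D}^{\bbZ^d}$. Consider the law of $(T^nx,(\psi_{J,x}(n+\cdot))_J)\in\tilde X$, where $x$ has law $\mu$ and $n$ is uniform in $\Lambda$. A weak limit $\tilde\mu$ of these laws is invariant and has first marginal $\mu$. Since that marginal is the same for every $N$, we have $\int f\prod_J\psi_J\,\mathrm{d}\tilde\mu\neq0$, where $\psi_J$ is the coordinate at the origin of the $J^{\mathrm{th}}$ factor.

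It remains to see that $\psi_J$ is $\Z_{|J|-1}^{H_J}$-measurable. For a finite set $\Phi\subset H_J$, let $\|\cdot\|_\Phi$ be the Gowers seminorm of order $|J|$ in which each side of the cube is the difference of two random elements of $\Phi$. On $(\bbZ/N\bbZ)^d$, Cauchy--Schwarz gives
\[|\bbE\,g\,\psi_{J,x}|\leq\|g\|_{H_J,\ldots,H_J}\leq\|g\|_\Phi\]
for every $g$. Apply this to a continuous function on $\tilde X$, sampled along the orbit and cut off to $\Lambda$. In the limit we obtain $|\int g\psi_J\,\mathrm{d}\tilde\mu|\leq\alpha^{-d}\|g\|_\Phi$ for continuous $g$, and hence for all bounded $g$. Letting $\Phi$ run through a F\o lner sequence shows that $\psi_J$ is orthogonal to every $g\perp\Z_{|J|-1}^{H_J}$.

For independent subgroups, freezing the far vertex of the cube gives the conclusion of Theorem~\ref{thm:fin} using only singletons $J$. The same proof then applies. \qed

\textbf{Proof of Theorem~\ref{thm:main}}\quad The systems that equal their own factor $\Z_s^H$ are closed under joinings and inverse limits. They therefore form an idempotent class in the sense of~\cite{AusI}, and so does any finite join of such classes. There are countably many of these joins, so Theorem 3.11 of~\cite{AusI} gives an extension that is \textbf{sated} for all of them. This means that a function orthogonal to a finite join of factors $\Z_s^H$ remains orthogonal to the corresponding factor of every further extension. By Lemma~\ref{lem:transfer}, a function on the sated system that is orthogonal to the right-hand side of~(\ref{eq:main}) has seminorm zero. This gives one inclusion, and the other is in (P1). \qed

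\textbf{Proof of Theorem~\ref{thm:char}}\quad We use the same sated extension.

\quad\textbf{(1)}\quad By Host~\cite[Proposition 1]{Host}, the linear averages tend to zero if some $f_i$ has seminorm zero for the list $(\langle\bp_i-\bp_j\rangle)_{j\neq i}$. The first assertion now follows from~(\ref{eq:main}).

Suppose the points are in general position. If $|J|\leq d$, then the directions indexed by $J$ are independent. By satedness and the second part of Lemma~\ref{lem:transfer}, the term indexed by $J$ lies in the join of the isotropy factors. If $|J|>d$, then $|J|\geq2$ and the directions generate a subgroup of finite index, so that term lies in $\Z_{k-1}^{\bbZ^d}$.

\quad\textbf{(2)}\quad Donoso, Ferr\'e Moragues, Koutsogiannis and Sun~\cite[Section 2.3]{DFKS} show that~(\ref{eq:av}) tends to zero if some $f_i$ has seminorm zero for the list consisting of $D$ copies of each $H_{ij}$, $j\neq i$. Here $D$ depends only on $d$, $k$ and the degrees. By~(\ref{eq:main}), the box factor of this list lies in $\bigvee_{j\neq i}\Z_{kD-1}^{H_{ij}}$. \qed

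\section{Closing remarks}

Theorem~\ref{thm:main} turns any estimate by box seminorms into a description of characteristic factors. For example, the averages of $(f_1\circ T_1^{n^2})(f_2\circ T_2^{n^2})$ are singled out in~\cite{AusII} as the next case to consider. In a pleasant extension, $f_i$ may be conditioned on the join of a pro-nilfactor of $T_i$ and one of $T_1T_2^{-1}$. The step in Theorem~\ref{thm:char}(2) is inherited from the seminorm estimate, and we have not tried to minimize it.

Our proof of Theorem~\ref{thm:fin} gives no bound on $M$. It would be interesting to know whether the quasi-polynomial bounds of~\cite{Leng} hold for all lists. The proof also uses large characteristic, in Section~\ref{sec:nil} and in the division by $s!$ in Subsection~\ref{subs:steps}, so it does not settle the corresponding problem over $\bbF_p^n$.

\appendix

\section{Background on simplicial cochains}\label{app}

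We refer to~\cite[Chapter 8]{Wei} for simplicial methods. All cochains take values in $\bbT$ unless stated otherwise. The first lemma extends a smoothing result of Austin and Moore~\cite{AM} for compact groups.

\begin{lem}\label{lem:small}
For each $p\geq1$ there is a constant $C$ such that, on any simplicial nilmanifold, every Borel $p$-cocycle $u$ with $\|u\|\leq1/C$ equals $\delta v$ for a Borel $v$ with $\|v\|\leq C\|u\|$. Consequently every Borel $(p-1)$-cochain $\Psi$ is within $C\|\delta\Psi\|$ of a cocycle.
\end{lem}

\textbf{Proof}\quad For a finite ordered simplicial complex $K$, let $B(K)$ be the set of simplicial maps $K\to B_\bullet$, and define $L(K)$ and $\G(K)$ similarly. Simplicial groups are Kan complexes, and $L_\bullet\to B_\bullet$ is a Kan fibration. So if $K'\subseteq K$ are both contractible, then $B(K)=L(K)/\G(K)$, and the restrictions $L(K)\to L(K')$ and $\G(K)\to\G(K')$ are onto. The fibres of $B(K)\to B(K')$ are then compact homogeneous spaces of a nilpotent group. Thus each member of $B(K')$ has a uniform random extension to $K$, and this restricts to the uniform extension on any intermediate contractible complex. In particular, if $K=K'*y$ is a cone with $y$ ordered last and $\rho$ is a simplex of $K'$, then the restriction to $\rho*y$ is a uniform extension of the restriction to $\rho$.

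Define $\beta$ on $B_p$ as the distance of $u$ from $0$. For $n=p-1,\ldots,0$, define $\beta$ on $B_n$ as the mean of $\beta$ over uniform extensions by a last vertex. Then $\int_{B_n}\beta=\|u\|$ for each $n$. On the single point $B_0$ we have $\beta=\|u\|$.

For each simplex $\tau$, define recursively $K_\tau:=K'_\tau*y_\tau$, where $K'_\tau$ is the union of $\tau$ and the complexes $K_{\tau'}$ of its proper faces. This is the standard prism from $\tau$ to its barycentric subdivision. The subcomplex $K'_\tau$ is its base together with its walls, and so is contractible.

By induction on $n\leq p$, extend each $x\in B_n$ to the prism over the $n$-simplex $\tau$. On the walls use the extensions already chosen for the faces of $x$. Then extend over the cone so that
\[\beta(\rho*y_\tau)\leq C_1\beta(\rho)\quad\hbox{for every simplex $\rho$ of $K'_\tau$ with }\dim\rho<p.\]
If $C_1$ is at least twice the number of these simplices, Markov's inequality shows that at least half of all extensions have this property. So the choice can be made Borel~\cite[Corollary 18.7]{Kec}.

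The prism identity now gives $u=\delta v_1+u_1$. Here $v_1(x)$ is a signed sum of $u$ over the prism on $x\in B_{p-1}$, and $u_1(x)$ is a signed sum of $u$ over the subdivision of $x\in B_p$. Each simplex in the first sum is an iterated cone on a face of $x$, so $\|v_1\|=O(\|u\|)$. Each simplex in the second is an iterated cone on a vertex, so $u_1$ is within $O(\|u\|)$ of $0$ everywhere.

If $\|u\|$ is small, the cocycle $u_1$ therefore lifts to a real cocycle that is uniformly $O(\|u\|)$. Averaging its cocycle identity over a last vertex shows that it is the coboundary of a cochain of the same size. This proves the first assertion. For the second, apply the first to $\delta\Psi$ if $\|\delta\Psi\|\leq1/C$, and use the zero cocycle otherwise. \qed

For lattices, the next lemma is a case of Ekedahl's results on numerical cochains~\cite{Eke}.

\begin{lem}\label{lem:poly}
Let $E_\bullet$ be the product of a simplicial finite-dimensional real vector space and a simplicial free Abelian group of finite rank in each degree, with $E_0=0$. Then the inclusion of polynomial cochains into Borel cochains on $E_\bullet$ is a quasi-isomorphism. On the nerve of $\bbZ^b$, every class has a multilinear representative, and every polynomial coboundary has a polynomial primitive of no larger degree.
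\end{lem}

\textbf{Proof}\quad First consider the nerve of $\Omega=\bbR^a\times\bbZ^b$. For coefficients in $R=\bbZ$ or $\bbR$, the Borel cohomology is the exterior algebra on the continuous homomorphisms $\Omega\to R$~\cite{Wig,AM}. The same is true for $R$-valued polynomial cochains. Indeed, the K\"unneth formula reduces this to one variable. There the complex is the cobar complex of the coalgebra of polynomials. Its cohomology is $\mathrm{Ext}_{R[[t]]}(R,R)$, unless the only polynomials are constants. This computation respects the filtration by degree. The five lemma for $\bbZ\to\bbR\to\bbT$ now gives all the assertions for nerves.

In general, the normalized chain complex of $E_\bullet$ vanishes in degree $0$. Shift it down by one, and let $\Omega_\bullet$ be the simplicial group that corresponds to the result under the Dold--Kan equivalence. By the Eilenberg--Zilber theorem, $E_\bullet$ is simplicially homotopy equivalent, through linear maps, to the diagonal of the bisimplicial group formed by the nerves of the $\Omega_n$. Both kinds of cochains respect such homotopies. A second application of Eilenberg--Zilber replaces the cochains on the diagonal by the total complex of the cochains on these nerves, and the first part applies to each nerve. \qed

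\parskip 0pt

\end{document}
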